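\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oT}{\mathbf{T}}
\newcommand{\oK}{\mathbf{K}}
\newcommand{\oP}{\mathbf{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sm}{\mathsf{m}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tr}{Tr}

\title{Low Energy Asymptotics for Dirac Operators with Random Vector Potentials}
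\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the integrated density of states $\sN(E)$ of the massless Dirac operator on $\R^2$ with a short range random vector potential of strength $g>0$. We prove that $\sN(E)$ has exact order $E^{2/z}|\log E|^{-2\kappa/z}$ as $E\to0^+$, where $\kappa$ is explicit and
\[
z=1+g/\pi\quad\text{if $g\le2\pi$,}\qquad
z=\sqrt{8g/\pi}-1\quad\text{if $g\ge2\pi$.}
\]
This establishes the continuously varying exponent predicted by Ludwig, Fisher, Shankar and Grinstein, and its freezing transition predicted by Motrunich, Damle and Huse and by Horovitz and Le Doussal. The result covers Gaussian and alloy-type potentials. For Gaussian potentials with $g\le2\pi$ we obtain a one term asymptotic formula. The proof counts approximate zero modes through the singular values of a Cauchy transform acting between two multiplicative chaos measures.
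\end{abstract}

\section{Introduction}

Let $A=A_1\,dx_1+A_2\,dx_2$ be a smooth magnetic potential on $\R^2$, with field $B=\nabla_1A_2-\nabla_2A_1$. The corresponding massless Dirac operator is
\[
\mathcal D_A=\sigma_1(-i\nabla_1-A_1)+\sigma_2(-i\nabla_2-A_2),
\]
where $\sigma_1,\sigma_2$ are Pauli matrices. For a bounded open set $U$ and $E>0$ let $\sN_U(E)$ be the largest dimension of a subspace of $C_0^\infty(U,\C^2)$ whose non-zero elements satisfy $\|\mathcal D_A\psi\|<E\|\psi\|$. This is the number of eigenvalues below $E^2$ of the Pauli operator $\mathcal D_A^2$ on $U$ with Dirichlet conditions. For small $E$ it counts approximate zero modes. Our subject is the number of these per unit area when $A$ is random.

\begin{defn}
Suppose the law of $A$ is invariant under translations by $\Z^2$ and set $\Lambda_a=(0,a)^2$. The \emph{integrated density of states} is
\[
\sN(E)=\lim_{a\to\infty}a^{-2}\,\Ex\,\sN_{\Lambda_a}(E).
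\]
\end{defn}

\begin{rem}
The limit exists because $\sN_U(E)$ is increasing in $U$ and superadditive over disjoint sets. When $A=0$ we have $\sN(E)=E^2/2\pi$.
\end{rem}

The operator $\mathcal D_A$ with a short range random potential was studied by Ludwig, Fisher, Shankar and Grinstein \cite{LFSG} in connection with the quantum Hall transition. It has become a basic model of a disordered system at criticality; see the review \cite{EM}. A field theoretic calculation in \cite{LFSG} predicts that disorder of strength $g$ replaces the law $E^2$ by $E^{2/z}$, with dynamical exponent $z=1+g/\pi$. It was later noticed that the exact zero energy solutions undergo a freezing transition at $g=2\pi$ (\cite{CMW}, \cite{CL}). Motrunich, Damle and Huse \cite{MDH} and Horovitz and Le Doussal \cite{HL} argued that beyond this point the exponent should be $z=\sqrt{8g/\pi}-1$; see also \cite{MRF}.

These arguments are not rigorous. The theory of Gaussian multiplicative chaos describes the zero energy solutions precisely, but it does not by itself count states of non-zero energy. The closest rigorous results known to us concern the Dyson singularity in one dimension (\cite{KV}) and a similar freezing transition for a random walk driven by the Gaussian free field (\cite{BDG}). We know of no earlier proof of the predicted exponent for any $g>0$.

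We consider two classes of potentials. Fix $g>0$ and a non-negative radial function $\rho\in C_0^\infty(\R^2)$ with $\int\rho=1$.

\begin{defn}
A \emph{Gaussian potential} of strength $g$ is given by $A_l=\sqrt g\,\rho*W_l$ for $l=1,2$, where $W_1$ and $W_2$ are independent white noises on $\R^2$. An \emph{alloy-type potential} of strength $g$ is given by
\[
A_l(x)=\sum_{j\in\Z^2}\omega_{j,l}\,\rho(x-j),\qquad l=1,2,
\]
where the $\omega_{j,l}$ are independent, identically distributed and bounded, with mean $0$ and variance $g$.
\end{defn}

Set $\beta=\sqrt{g/2\pi}$ and
\begin{equation}\label{exponents}
z=\begin{cases}1+2\beta^2&\text{if $\beta\le1$,}\\4\beta-1&\text{if $\beta\ge1$,}\end{cases}
\qquad
\kappa=\begin{cases}0&\text{if $\beta<1$,}\\1/2&\text{if $\beta=1$,}\\3\beta/2&\text{if $\beta>1$.}\end{cases}
\end{equation}
We can now state our theorem.

\begin{thm}\label{main}
Let $A$ be a Gaussian or alloy-type potential of strength $g>0$. There exists $C>0$ such that
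\begin{equation}\label{maineq}
C^{-1}\le\frac{\sN(E)}{E^{2/z}\,|\log E|^{-2\kappa/z}}\le C
\end{equation}
for all sufficiently small $E>0$. If $A$ is Gaussian and $g\le2\pi$ then the ratio in \eqref{maineq} converges as $E\to0^+$.
\end{thm}

Thus both predicted exponents are correct. Moreover the order of $\sN(E)$, including its logarithmic factor, depends on the disorder only through $g$. The mean density $\sN(E)/E$ tends to $0$ when $g<\pi$ and to $\infty$ when $g>\pi$. We do not prove convergence of the ratio for $g>2\pi$ or for alloy-type potentials.

Our approach has parallels with Elton's work on Erd\H{o}s--Solovej zero modes \cite{E2}. There the approximate zero modes of a strong field of variable sign (\cite{E1}) are controlled by two devices. First, a change of potential alters the small eigenvalues of a two dimensional Dirac operator only by a \emph{factor}, however small they are (\cite[Corollary 4.3]{E2}). Secondly, the counting problem is transferred to a compact non-self-adjoint operator, whose singular values are estimated by separating a principal part from parts of small norm or small rank (\cite[Sections 5--7]{E2}).

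We apply similar devices across all length scales. The first is explicit in the Aharonov--Casher factorisation \cite{AC}, which is also the starting point of the physical arguments cited above. The factors then accumulate into a pair of random measures, and the non-self-adjoint operator is the Cauchy transform between these measures. Its principal part comes from one scale $L$, determined by $E$. Longer scales contribute few singular values, while shorter scales rarely contribute a large one. The dyadic estimates follow the tradition of Birman and Solomyak \cite{BS}.

\medskip

Section \ref{stream:sec} recalls the factorisation. In Section \ref{scale:sec} Theorem \ref{main} is restated in terms of $L$, and the required properties of the random measures are collected in Proposition \ref{measures}. The problem is transferred to singular values in Section \ref{inv:sec} and these are estimated in Section \ref{sing:sec}. The bounds \eqref{maineq} are obtained in Section \ref{bounds:sec} and the limit in Section \ref{limit:sec}. The proof of Proposition \ref{measures} is purely probabilistic and occupies Sections \ref{gauss:sec} and \ref{alloy:sec}.

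\subsubsection*{Notation}

We identify $\R^2$ with $\C$ and set $\bar\partial=\frac12(\nabla_1+i\nabla_2)$. We write $\D_r=\{|x|<r\}$ and $\D=\D_1$. All squares have sides parallel to the axes. Multiplication by the indicator function of $U$ is written $1_U$. The constant $C$ may change from line to line.

For a compact operator $\oT$ and $s>0$ let $n(s,\oT)$ be the number of singular values of $\oT$ exceeding $s$. We use the inequalities of Weyl and Fan (\cite{F}) in the form
\begin{gather}
n(s+s',\oT+\oT')\le n(s,\oT)+n(s',\oT'),\label{Wsum}\\
n\bigl(\|\oP\|\,\|\oP'\|\,s,\ \oP\oT\oP'\bigr)\le n(s,\oT).\label{Wprod}
\end{gather}

\section{Stream functions}\label{stream:sec}

Let $\phi$ be a smooth real function with $-\Delta\phi=B$. Then $A$ is gauge equivalent to $\nabla_2\phi\,dx_1-\nabla_1\phi\,dx_2$. In this gauge a direct calculation gives
\[
\|\mathcal D_A\psi\|^2=\|Q_\phi\psi_1\|^2+\|Q_{-\phi}\overline{\psi_2}\|^2,
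\qquad Q_\phi=2e^{\phi}\,\bar\partial\,e^{-\phi}.
\]
Define $\sM_U(E)$ and $\sM(E)$ in the same way as $\sN_U(E)$ and $\sN(E)$, using $Q_\phi$ on scalar functions in place of $\mathcal D_A$. Then $\sN$ is the sum of the functions $\sM$ belonging to $A$ and to $-A$. Each of our two classes is preserved by $A\mapsto-A$, so it is enough to study $\sM$.

\begin{rem}
The Rayleigh quotient of $Q_\phi$ at $e^\phi u$ is $2\|e^\phi\bar\partial u\|/\|e^\phi u\|$. Adding $\phi'$ to $\phi$ therefore changes each min-max value on $U$ by a factor of at most $\exp(\osc_U\phi')$. This is the form taken here by the stability property which is derived in \cite{E2} from a spin-field estimate.
\end{rem}

To construct $\phi$ for our potentials set
\[
f_1=\frac1{2\pi}\nabla_2(\rho*\log|\cdot|),\qquad f_2=-\frac1{2\pi}\nabla_1(\rho*\log|\cdot|).
\]
Then $|\nabla^\alpha f_l(x)|\le C_\alpha(1+|x|)^{-1-|\alpha|}$, while $f_1^2+f_2^2=(2\pi|x|)^{-2}$ for large $|x|$. In the Gaussian and alloy-type cases respectively we take
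\begin{align*}
\phi(x)&=\sqrt g\sum_l\int[f_l(x-y)-f_l(-y)]\,W_l(dy),\\
\phi(x)&=\sum_{j,l}\omega_{j,l}\,[f_l(x-j)-f_l(-j)].
\end{align*}
These expressions converge in mean square in every local Sobolev space. Hence $\phi$ is almost surely smooth, with $-\Delta\phi=B$. The law of its increments is invariant under translations by $\R^2$ and $\Z^2$ respectively.

For $1\le|\alpha|\le3$ the variables $\nabla^\alpha\phi(x)$ are sub-Gaussian uniformly in $x$, since their coefficients are uniformly square summable. The oscillation of $\phi$ on a square $U$ of side $6$ is at most $C\sum_{1\le|\alpha|\le3}\|\nabla^\alpha\phi\|_{L^1(U)}$. Jensen's inequality therefore gives
\begin{equation}\label{osc}
\Ex\exp(2\osc_U\phi)\le C
\end{equation}
uniformly over such squares.

In the Gaussian case Green's formula also gives
\begin{equation}\label{gff}
\Ex\Bigl(\int\phi\,d\nu\Bigr)^2=-\beta^2\iint\log|x-y|\,(\rho*\nu)(x)\,(\rho*\nu)(y)\,dx\,dy
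\end{equation}
for every finitely supported signed measure $\nu$ of total mass $0$. Thus $\phi/\beta$ is a mollified Gaussian free field, up to an additive constant.

\section{Reduction to a single scale}\label{scale:sec}

For $L\ge1$ set
\[
\eps(L)=L^{-z}(1+\log L)^\kappa .
\]
Since $\kappa<z$ this is a decreasing bijection from $[1,\infty)$ onto $(0,1]$. Since $z>1$ we have $L\eps(L)\to0$ as $L\to\infty$. The next result says that a square of side $L$ accounts for roughly one state of energy below $\eps(L)$.

\begin{thm}\label{scale}
We have
\[
0<\liminf_{L\to\infty}L^2\sM(\eps(L))\le\limsup_{L\to\infty}L^2\sM(\eps(L))<\infty.
\]
If $A$ is Gaussian and $\beta\le1$ then the two limits agree.
\end{thm}

This is proved in Sections \ref{bounds:sec} and \ref{limit:sec}.

\begin{proof}[Proof of Theorem \ref{main}]
Define $L$ by $\eps(L)=E$. As $E\to0^+$ we have $\log L\sim|\log E|/z$, so
\[
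L^{-2}=E^{2/z}(1+\log L)^{-2\kappa/z}\sim z^{2\kappa/z}E^{2/z}|\log E|^{-2\kappa/z}.
\]
Now apply Theorem \ref{scale} to $A$ and to $-A$, and add the results.
\end{proof}

Given a closed square $\Omega$ and a random constant $\zeta=\zeta_{L,\Omega}$, define measures on $\Omega$ by
\begin{equation}\label{mudef}
d\mu_L^\pm(x)=L\eps(L)\exp\bigl(\pm2[\phi(Lx)-\zeta]\bigr)\,dx.
\end{equation}
Put $q=2$ if $\beta<1$ and $q=3/(4\beta)$ if $\beta\ge1$. In both cases \eqref{exponents} gives
\[
q>2/z.
\]

\begin{prop}\label{measures}
For each $\Omega$ the constants $\zeta$ can be chosen (on an enlarged probability space if necessary) so that the following hold.
\begin{enumerate}
\item[(a)] $\sup_{L\ge1}\Ex\bigl[(\mu_L^+(\Omega)\,\mu_L^-(\Omega))^{q/2}\bigr]<\infty$.
\item[(b)] With the supremum taken over all squares $S\subset\Omega$ of side $r$,
\[
\lim_{r\to0}\ \limsup_{L\to\infty}\ \sup_S\ \Ex\bigl[(1+r^{-z-2}\mu_L^\pm(S))^{-1}\bigr]=0.
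\]
\item[(c)] If $A$ is Gaussian and $\beta\le1$ then $(\mu_L^+,\mu_L^-)$ converges in law as $L\to\infty$, for the weak topology on finite measures on $\Omega$.
\end{enumerate}
\end{prop}

The Gaussian case is proved in Section \ref{gauss:sec} and the alloy-type case in Section \ref{alloy:sec}.

In Sections \ref{inv:sec} to \ref{limit:sec} the lengths $L$, $\ell$ and $R$ are \emph{admissible}. This means that they are at least $1$ and, in the alloy-type case, are powers of $2$. Translations by $\ell\Z^2$ then preserve the law of the increments of $\phi$.

\section{Inversion}\label{inv:sec}

For a compactly supported $v\in L^1(\R^2)$ define
\[
\oT(v)u=e^{\phi}\,\bigl(v*(e^{-\phi}u)\bigr).
\]
This operator depends only on the increments of $\phi$, and $\oT(v)1_U$ is compact on $L^2(\R^2)$ for bounded $U$. Set
\[
\sn(s,v)=\limsup_{a\to\infty}a^{-2}\,\Ex\,n\bigl(s,\oT(v)1_{\Lambda_a}\bigr).
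\]
By \eqref{Wprod} the expectation increases with $a$, so we may restrict $a$ to multiples of any fixed length. From \eqref{Wsum} we get
\begin{equation}\label{nsum}
\sn(s+s',v+v')\le\sn(s,v)+\sn(s',v').
\end{equation}

For any kernel $v$ and any $t>0$ write $v_t(x)=t^{-1}v(x/t)$. Let $\oK_L(v)$ be the operator from $L^2(\Omega,\mu_L^-)$ to $L^2(\Omega,\mu_L^+)$ given by
\[
\oK_L(v)u(x)=\int_\Omega v(x-y)\,u(y)\,d\mu_L^-(y).
\]
Dilating by $L$ and multiplying by the square roots of the densities in \eqref{mudef} gives
\begin{equation}\label{TK}
n\bigl(s/\eps(L),\,1_{L\Omega}\oT(v_L)1_{L\Omega}\bigr)=n\bigl(s,\oK_L(v)\bigr).
\end{equation}

Choose $\chi\in C_0^\infty(\D)$ with $\chi=1$ on $\D_{1/2}$ and set
\[
c(x)=\frac{\chi(x)}{2\pi x},\qquad b(x)=-\frac{\bar\partial\chi(x)}{\pi x}.
\]
Then $b\in C_0^\infty(\D)$ and $2\bar\partial c=\delta_0-b$. Consequently, on $C_0^\infty(\R^2)$,
\begin{equation}\label{param}
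\oT(c_R)Q_\phi=Q_\phi\oT(c_R)=I-R^{-1}\oT(b_R).
\end{equation}

\begin{prop}\label{inversion}
For $E>0$ and $0<\delta<1$ we have
\begin{align*}
\sM(E)&\le\sn\bigl((1-\delta)/E,c_R\bigr)+\sn(\delta R,b_R),\\
\sn\bigl((1+\delta)/E,c_R\bigr)&\le\sM(E)+\sn(\delta R,b_R).
\end{align*}
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda_a$ and $n_0=n(\delta R,\oT(b_R)1_\Lambda)$. There is a subspace $V_0\subset L^2(\Lambda)$ of codimension $n_0$ on which $R^{-1}\oT(b_R)$ has norm at most $\delta$. Similarly there is a subspace $V_1$ of codimension $n_1=n((1-\delta)/E,\oT(c_R)1_\Lambda)$ on which $\oT(c_R)$ has norm at most $(1-\delta)/E$.

If $\sM_\Lambda(E)>n_0+n_1$ we can find a non-zero $u\in C_0^\infty(\Lambda)\cap V_0$ with $Q_\phi u\in V_1$ and $\|Q_\phi u\|<E\|u\|$. Then \eqref{param} gives $\|u\|<(1-\delta)\|u\|+\delta\|u\|$, which is impossible. Hence $\sM_\Lambda(E)\le n_0+n_1$.

Now let $n_2=n((1+\delta)/E,\oT(c_R)1_\Lambda)$. By density there is a subspace $V_2\subset C_0^\infty(\Lambda)$ of dimension $n_2$ whose non-zero elements satisfy $E\|\oT(c_R)w\|>(1+\delta)\|w\|$. For non-zero $w\in V_2\cap V_0$ put $u=\oT(c_R)w$. This function is smooth and compactly supported in $\Lambda'=(-R,a+R)^2$, and \eqref{param} gives
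\[
\|Q_\phi u\|\le(1+\delta)\|w\|<E\|u\|.
\]
Hence $\sM_{\Lambda'}(E)\ge n_2-n_0$. In both estimates take expectations, divide by $a^2$ and let $a\to\infty$.
\end{proof}

\section{Counting singular values}\label{sing:sec}

A smooth kernel produces few singular values, however irregular the two measures are.

\begin{lem}\label{smooth}
Let $v\in C_0^\infty(\R^2)$ and $p>0$. There is a constant $C$, depending only on $v$, $p$ and $\Omega$, such that
\[
n(s,\oK_L(v))\le Cs^{-p}\bigl(\mu_L^+(\Omega)\,\mu_L^-(\Omega)\bigr)^{p/2}.
\]
\end{lem}

\begin{proof}
Put $\tau=(\mu_L^+(\Omega)\mu_L^-(\Omega))^{1/2}$. Expand $v$ in a Fourier series $\sum_{j\ge1}a_je^{i\xi_j\cdot x}$ on a large square containing $\Omega-\Omega$ and the support of $v$. Order the frequencies by modulus, so that $a_j$ decays faster than any power of $j$. The kernel $e^{i\xi_j\cdot(x-y)}$ gives a rank one operator of norm $\tau$. The $k$th singular value of $\oK_L(v)$ is therefore at most $\tau\sum_{j\ge k}|a_j|\le C\tau k^{-1/p}$.
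\end{proof}

By an \emph{$\ell$-tile} we mean a translate of $[0,\ell]^2$ by an element of $\ell\Z^2$.

\begin{lem}\label{tiles}
Let $v\in C_0^\infty(\D)$ and $0<p\le q$. Suppose $\mathcal S$ is a finite set of $\ell$-tiles, and each $\oP_S$ is multiplication by an indicator function. Then
\begin{equation}\label{tile1}
\Ex\,n\Bigl(s,\sum_{S\in\mathcal S}\oP_S\oT(v_\ell)1_S\Bigr)\le C\,\#\mathcal S\,(s\eps(\ell))^{-p},
\end{equation}
with $C$ independent of $s$, $\ell$, $\mathcal S$ and the $\oP_S$. In particular
\begin{equation}\label{tile2}
\sn(s,v_\ell)\le C\ell^{-2}(s\eps(\ell))^{-p}.
\end{equation}
Furthermore
\begin{equation}\label{tile3}
\sn(s,c_\ell)\le Cs^{-2}\qquad\text{for $1\le\ell<2$.}
\end{equation}
\end{lem}

\begin{proof}
Let $S^*$ be the square concentric with $S$ of side $3\ell$. The term indexed by $S$ maps $L^2(S)$ into $L^2(S^*)$. Split $\mathcal S$ into nine classes, in each of which the squares $S^*$ have disjoint interiors. The sum over one class is an orthogonal sum. By \eqref{Wsum} and \eqref{Wprod} the count in \eqref{tile1} is therefore at most
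\[
\sum_{S\in\mathcal S}n\bigl(s/9,\,1_{S^*}\oT(v_\ell)1_{S^*}\bigr).
\]
By \eqref{TK} each summand has the law of $n(s\eps(\ell)/9,\oK_\ell(v))$ with $\Omega=[-1,2]^2$. Lemma \ref{smooth} and Proposition \ref{measures}(a) now give \eqref{tile1}, and \eqref{tile2} follows.

The same splitting applies to $c_\ell$. From $2\bar\partial c=\delta_0-b$ we get $|\widehat{c_\ell}(\xi)|\le C(1+|\xi|)^{-1}$ for $1\le\ell<2$. On $S^*$ convolution by $c_\ell$ is a compression of the corresponding convolution on a torus of fixed size. Its $k$th singular value is thus at most $Ck^{-1/2}$. Restoring the factors $e^{\pm\phi}$ by means of \eqref{Wprod} gives
\[
n\bigl(s/9,\,1_{S^*}\oT(c_\ell)1_{S^*}\bigr)\le Cs^{-2}\exp(2\osc_{S^*}\phi).
\]
Now \eqref{tile3} follows from \eqref{osc}.
\end{proof}

It is convenient to measure lengths in units of $L$ and energies in units of $\eps(L)$. Set
\[
\sm_L(s,v)=L^2\,\sn\bigl(s/\eps(L),v_L\bigr).
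\]
This also satisfies \eqref{nsum}. We next show that scales far from $L$ contribute little.

\begin{prop}\label{tails}
Let $0<p<2/z$. There exist $C,\alpha>0$ such that, for all $\eta>0$ and integers $0\le J\le J'$,
\begin{equation}\label{long}
\sm_L(\eta,c_{2^{J'}}-c_{2^J})\le C\eta^{-p}2^{-\alpha J}.
\end{equation}
If $L\ge2^J$ we also have
\begin{equation}\label{short}
\sm_L(\eta,c_{2^{-J}})\le C\eta^{-q}2^{-\alpha J}+C\eta^{-2}(L\eps(L))^2.
\end{equation}
\end{prop}

\begin{proof}
Let $v=c-c_{1/2}\in C_0^\infty(\D)$, so that $v_\ell=c_\ell-c_{\ell/2}$. For $j\in\Z$ put $\eta_j=\eta/(8+8j^2)$; these numbers have sum at most $\eta/2$. If $\ell=2^jL\ge1$ then
\[
\eps(L)/\eps(\ell)\le2^{jz}(1+|j|)^\kappa.
\]
For $p'\in\{p,q\}$ estimate \eqref{tile2} therefore gives
\begin{equation}\label{onescale}
\sm_L(\eta_j,v_{2^j})\le C\eta^{-p'}\,2^{j(zp'-2)}\,(1+|j|)^{(2+\kappa)p'}.
\end{equation}
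To obtain \eqref{long} take $p'=p$ and sum over $J<j\le J'$ using \eqref{nsum}. The terms decay geometrically because $zp<2$.

For \eqref{short} let $j_0\le-J$ be the integer with $1\le2^{j_0}L<2$, and write
\[
c_{2^{-J}}=c_{2^{j_0}}+\sum_{j_0<j\le-J}v_{2^j}.
\]
Apply \eqref{tile3} to the first term, with threshold $\eta/2$. Apply \eqref{onescale} with $p'=q$ to the others. These decay geometrically as $j$ decreases because $zq>2$.
\end{proof}

\begin{cor}\label{sandwich}
Let $0<p<2/z$. For $0<2\eta<s$ and any integer $J\ge0$ we have
\begin{align*}
L^2\sM(\eps(L)/s)&\le\sm_L(s-2\eta,c_{2^J})+C\eta^{-p}2^{-\alpha J},\\
L^2\sM(\eps(L)/s)&\ge\sm_L(s+2\eta,c_{2^J})-C\eta^{-p}2^{-\alpha J},
\end{align*}
where $C$ and $\alpha$ are as in Proposition \ref{tails}.
\end{cor}

\begin{proof}
Use Proposition \ref{inversion} with $E=\eps(L)/s$, $\delta=\eta/s$ and $R=2^{J'}L$. Replace $c_R$ by $c_{2^JL}$ using \eqref{nsum} and \eqref{long}. Finally let $J'\to\infty$. The remaining error disappears, since \eqref{tile2} with exponent $1/z$ gives
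\[
\sn(\delta R,b_R)\le CR^{-2}(\delta R\eps(R))^{-1/z}\le C\delta^{-1/z}R^{-1}.\qedhere
\]
\end{proof}

\section{The upper and lower bounds}\label{bounds:sec}

\begin{proof}[Proof of the upper bound in Theorem \ref{scale}]
Take $s=1$, $\eta=1/4$ and $J=0$ in Corollary \ref{sandwich}. Together with \eqref{short} this gives
\[
L^2\sM(\eps(L))\le\sm_L(\tfrac12,c)+C\le C
\]
for admissible $L$. Since $\sM$ is increasing the bound extends to all $L\ge1$.
\end{proof}

The lower bound relies on the freedom to take $p$ as small as we please in Corollary \ref{sandwich}. The long scales then remove only $O(s^{-p})$ singular values above $s$. It is therefore enough to show that $\oK_L(c)$ has $m$ singular values larger than some fixed power of $1/m$.

\begin{lem}\label{dipoles}
Let $\Omega=[0,1/4]^2$. For a positive integer $m$ put $r=1/(200m^2)$. If $m$ is sufficiently large then
\[
\liminf_{L\to\infty}\Ex\,n\bigl(r^{z+2},\oK_L(c)\bigr)\ge m/2.
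\]
\end{lem}

\begin{proof}
For $0\le j<m$ define subsquares of $\Omega$ by
\[
S_j=[0,r]^2+\frac j{8m},\qquad S_j'=S_j+3r,
\]
the translations being along the real axis. Let $G_{jk}$ be the mean value of $1/(x-y)$ over $(x,y)\in S_j'\times S_k$ with respect to $\mu_L^+\otimes\mu_L^-$.

If $j=k$ then $\operatorname{Re}(x-y)\ge2r$ and $|x-y|^2\le17r^2$, so $\operatorname{Re}G_{jj}\ge2/(17r)\ge23m^2$. If $j\ne k$ then $|x-y|\ge1/(8m)-4r\ge1/(16m)$. The off-diagonal part of any principal submatrix of $G$ thus has norm at most $16m^2$. It follows that all singular values of such a submatrix are at least $7m^2>2\pi$, whatever the measures may be.

On $\Omega\times\Omega$ we have $c(x-y)=1/(2\pi(x-y))$. The matrix of $\oK_L(c)$ between the normalised indicator functions of the $S_k$ and the $S_j'$ is therefore
\[
\mu_L^+(S_j')^{1/2}\ \frac{G_{jk}}{2\pi}\ \mu_L^-(S_k)^{1/2}.
\]
Call $j$ \emph{good} if $\mu_L^+(S_j')$ and $\mu_L^-(S_j)$ are both at least $r^{z+2}$. All singular values of the submatrix formed by the good indices exceed $r^{z+2}$. By \eqref{Wprod}, $n(r^{z+2},\oK_L(c))$ is at least the number of good indices.

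Finally, Proposition \ref{measures}(b) and Markov's inequality show that each index is good with probability at least $1/2$, provided $m$ is large and $L$ is large in terms of $m$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{scale}]
Keep the notation of Lemma \ref{dipoles}. The translates of $L\Omega$ by $2L\Z^2$ are separated by more than $L$, while $c_L$ is supported in $\D_L$. The compression of $\oT(c_L)$ to a finite union of these translates is thus an orthogonal sum. From \eqref{Wprod} and \eqref{TK} we get
\[
\sm_L(r^{z+2},c)\ge\tfrac14\,\Ex\,n\bigl(r^{z+2},\oK_L(c)\bigr).
\]
Apply Corollary \ref{sandwich} with
\[
s=\tfrac23r^{z+2},\qquad\eta=\tfrac14s,\qquad J=0,\qquad p=\frac1{4(z+2)}.
\]
Since $\eta^{-p}\le Cm^{1/2}$, Lemma \ref{dipoles} leads to
\[
\liminf_{L\to\infty}L^2\sM(\eps(L)/s)\ge m/8-Cm^{1/2},
\]
with $C$ independent of $m$. Fix a large $m$ for which the right hand side is positive. For every large $L'$ there is an admissible $L$ with $L'\le L\le CL'$ and $\eps(L)/s\le\eps(L')$. The monotonicity of $\sM$ completes the proof.
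\end{proof}

\section{Existence of the limit}\label{limit:sec}

In this section $A$ is Gaussian and $\beta\le1$.

\begin{lem}\label{conv}
For any square $\Omega$, any $w\in C_0^\infty(\R^2)$ and $0<\eta<1$ we have
\[
\limsup_{L\to\infty}\Ex\,n(1+\eta,\oK_L(w))\le\liminf_{L\to\infty}\Ex\,n(1-\eta,\oK_L(w))<\infty.
\]
\end{lem}

\begin{proof}
Let $\oK_\infty$ be the operator defined by $w$ and the limiting pair of measures in Proposition \ref{measures}(c). Along any sequence $L\to\infty$ Skorokhod's theorem allows us to assume that the measures converge almost surely.

For $k\ge1$ the quantity $\Tr(\oK_L(w)^*\oK_L(w))^k$ is the integral of a fixed continuous function against $(\mu_L^+\otimes\mu_L^-)^{\otimes k}$. It therefore converges to $\Tr(\oK_\infty^*\oK_\infty)^k$. Writing $s_j$ for the singular values, the measures $\sum_js_j^2\delta_{s_j^2}$ have uniformly bounded supports and convergent moments, so they converge weakly. Hence, almost surely,
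\[
\limsup n(1+\eta,\oK_L(w))\le n(1,\oK_\infty)\le\liminf n(1-\eta,\oK_L(w)).
\]
These counts have bounded second moments, by Lemma \ref{smooth} with $p=q/2$ and Proposition \ref{measures}(a). We may therefore pass to expectations. The result follows since $\Ex\,n(1,\oK_\infty)$ does not depend on the sequence.
\end{proof}

\begin{proof}[Proof of convergence in Theorem \ref{scale}]
Let $F^+(s)$ and $F^-(s)$ be the upper and lower limits of $L^2\sM(\eps(L)/s)$ as $L\to\infty$. If $\eps(L')=\eps(L)/s$ then $L'/L\to s^{1/z}$, so $F^\pm(s)=s^{-2/z}F^\pm(1)$. It is thus enough to prove
\begin{equation}\label{goal}
F^+(1+5\eta)\le F^-(1-5\eta)\qquad\text{for $0<\eta<1/10$.}
\end{equation}

Fix $\eta$, let $J\ge1$ and set $w=c_{2^J}-c_{2^{-J}}\in C_0^\infty(\R^2)$. Corollary \ref{sandwich} and \eqref{short} give
\begin{equation}\label{trunc}
\begin{split}
F^+(1+5\eta)&\le\limsup_{L\to\infty}\sm_L(1+2\eta,w)+C_\eta2^{-\alpha J},\\
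F^-(1-5\eta)&\ge\liminf_{L\to\infty}\sm_L(1-2\eta,w)-C_\eta2^{-\alpha J}.
\end{split}
\end{equation}

Let $H$ be a multiple of $2^J$ and take $\Omega=[0,H]^2$. For $a$ a multiple of $HL$ divide $\Lambda_a$ into translates $U$ of $L\Omega$. Divide each $U$ into $\ell$-tiles $S$, where $\ell=2^JL$. Then
\[
\oT(w_L)1_{\Lambda_a}=\sum_U1_U\oT(w_L)1_U+\sum_U\sum_{S\subset U}(1-1_U)\oT(w_L)1_S .
\]
The first sum is orthogonal and its terms are described by \eqref{TK}. In the second sum only tiles meeting $\partial U$ contribute, and there are at most $4H$ of these for each $U$. Moreover $w_L=v_\ell$ with $v=c-c_{4^{-J}}\in C_0^\infty(\D)$, while $\eps(L)/\eps(\ell)\le2^{Jz}$. Applying \eqref{tile1} to the second sum with threshold $\eta/\eps(L)$, and then using \eqref{Wsum}, we obtain
\begin{align*}
\sm_L(1+2\eta,w)&\le H^{-2}\,\Ex\,n(1+\eta,\oK_L(w))+C_{\eta,J}H^{-1},\\
\sm_L(1-2\eta,w)&\ge H^{-2}\,\Ex\,n(1-\eta,\oK_L(w))-C_{\eta,J}H^{-1}.
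\end{align*}
Together with \eqref{trunc} and Lemma \ref{conv} this gives
\[
F^+(1+5\eta)\le F^-(1-5\eta)+2C_\eta2^{-\alpha J}+2C_{\eta,J}H^{-1}.
\]
Letting $H\to\infty$ and then $J\to\infty$ proves \eqref{goal}.
\end{proof}

\section{The measures for Gaussian potentials}\label{gauss:sec}

Fix $\Omega$. Choose $R_0$ so large that $\D_{R_0}$ contains $\Omega\cup[0,1]^2$ with a margin exceeding the diameter of the support of $\rho$. Let $X$ be the centred Gaussian distribution on $\D_{R_0}$ with covariance $\log(2R_0/|x-y|)$; this kernel is positive definite there (see \cite{RV}). Set $\rho^L(x)=L^2\rho(Lx)$ and $X_L=\rho^L*X$. The covariance of $X_L$ depends only on $x-y$, and $\Ex X_L(x)^2-\log L$ is a constant. Uniformly in $L\ge1$ we have
\begin{equation}\label{cov}
\begin{split}
\Ex\,X_L(x)X_L(y)&=-\log\max\{|x-y|,L^{-1}\}+O(1),\\
\Ex\,(X_L(x)-X_L(y))^2&\le CL|x-y|\qquad\text{if $|x-y|\le L^{-1}$.}
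\end{split}
\end{equation}

By \eqref{gff} the fields $\phi(L\,\cdot)$ and $\beta X_L$ have increments with the same law on $\Omega$. We can thus choose $\zeta$ so that $\phi(L\,\cdot)-\zeta$ has the law of $\beta X_L$. Proposition \ref{measures} only concerns laws, so we take
\[
d\mu_L^\pm=L\eps(L)\,e^{\pm2\beta X_L}\,dx
\]
from now on.

We quote three known results. For (i) see \cite{K}, \cite{RV} and \cite{B} when $\gamma<2$, and \cite{DRSV1}, \cite{DRSV2}, \cite{JSW} and \cite{L} when $\gamma=2$. Part (ii) is from \cite{Ac} and part (iii) is Kahane's convexity inequality \cite{K}.

\begin{thm}\label{known}
\begin{enumerate}
\item[(i)] For $0<\gamma<2$ the measures $\exp(\gamma X_L-\frac12\gamma^2\Ex X_L^2)\,dx$ converge vaguely on $\D_{R_0}$, in probability, as $L\to\infty$. For $\gamma=2$ the same holds after multiplication by $(\log L)^{1/2}$. In both cases the limit almost surely gives positive mass to every non-empty open set.
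\item[(ii)] For any family of continuous centred Gaussian fields satisfying \eqref{cov} on a fixed square, the maximum minus $2\log L-\frac34\log\log L$ is tight as $L\to\infty$.
\item[(iii)] Let $V$ and $V'$ be piecewise continuous centred Gaussian fields on a square, with $\Ex\,V(x)V(y)\le\Ex\,V'(x)V'(y)$ for all $x,y$. For $0<p\le1$,
\[
\Ex\Bigl(\int e^{V'-\frac12\Ex V'^2}dx\Bigr)^p\le\Ex\Bigl(\int e^{V-\frac12\Ex V^2}dx\Bigr)^p.
\]
\end{enumerate}
\end{thm}

When $\beta\ge1$ we compare $X_L$ with a branching random walk. Attach an independent centred Gaussian variable of variance $\log2$ to each dyadic subsquare $u$ of $[0,1]^2$ of generation $|u|\ge1$. Let $V_u$ be the sum of the variables attached to $u$ and its ancestors, and set
\[
Y_u=4|u|\log2-2V_u,\qquad Z_m=\sum_{|u|=m}e^{-\beta Y_u}.
\]
Estimates of the following kind are known (see \cite{HS}, \cite{Ai} and \cite{M}). We include the usual barrier argument because we need uniformity in both variables.

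\begin{lem}\label{brw}
If $\beta\ge1$ then $\Pb(m^\kappa Z_m>e^{\beta t})\le C(1+t)e^{-t}$ for all $t\ge0$ and $m\ge16$.
\end{lem}

\begin{proof}
Let $(Y_k)$ be the centred Gaussian random walk with $Y_0=0$ and step variance $4\log2$. Write $u_1,\dots,u_k=u$ for the ancestral line of $u$. A Gaussian change of measure gives
\begin{equation}\label{mto}
\Ex\sum_{|u|=k}F(Y_{u_1},\dots,Y_{u_k})=\Ex\bigl[e^{Y_k}F(Y_1,\dots,Y_k)\bigr]
\end{equation}
for $F\ge0$. We also use the classical ballot estimate
\begin{equation}\label{ballot}
\Pb(Y_j\ge-y\text{ for }j\le k)\le C(1+y)(1+k)^{-1/2},\qquad y\ge0.
\end{equation}

Split the first $k\ge3$ steps into three blocks of nearly equal length. Given the outer blocks, the sum of the middle block has density $O(k^{-1/2})$. Applying \eqref{ballot} to the first block, and to the last block read backwards, gives
\[
\Pb(Y_j\le0\text{ for }j\le k,\ Y_k\ge-y)\le C(1+y)^2(1+k)^{-3/2}.
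\]
This is trivial for $k<3$. Now decompose a walk at the time $i$ of its minimum, and reverse the first part. We get
\begin{align}
\Pb\bigl(Y_j\ge-y-2\log(1+j)\text{ for }j\le k\bigr)
&\le C\sum_{i=0}^k\frac{(1+y+2\log(1+i))^2}{(1+i)^{3/2}(1+k-i)^{1/2}}\notag\\
&\le C(1+y)^2(1+k)^{-1/2}.\label{curved}
\end{align}

For $0\le k\le m$ define a barrier by $h_k=-t$ if $\beta=1$, and by
\[
h_k=-t+\max\bigl\{0,\ \tfrac32\log m-2\log(m-k+1)\bigr\}
\]
if $\beta>1$. Then $h_k\ge-t$ and $h_k-h_{k-j}\le2\log(1+j)$. Use three blocks again, with \eqref{ballot} for the first and \eqref{curved} for the last. For $k\ge3$ this gives
\begin{equation}\label{bridge}
\Pb\bigl(Y_j\ge h_j\text{ for }j<k,\ |Y_k-h_k|\le y\bigr)\le C(1+t)(1+y)^3k^{-3/2}.
\end{equation}

Let $\mathcal G$ be the event that $Y_u\ge h_{|u|}$ whenever $1\le|u|\le m$. By \eqref{mto},
\[
1-\Pb(\mathcal G)\le\sum_{k=1}^m\Ex\bigl[e^{Y_k};\ Y_j\ge h_j\text{ for }j<k,\ Y_k<h_k\bigr].
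\]
The events on the right are disjoint, so the terms with $h_k=-t$ contribute at most $e^{-t}$ in total. In every other term $k>m/2$. Splitting according to the integer part of $h_k-Y_k$ and using \eqref{bridge}, such a term is at most
\[
C(1+t)m^{-3/2}e^{h_k}=C(1+t)e^{-t}(m-k+1)^{-2}.
\]
Hence $1-\Pb(\mathcal G)\le C(1+t)e^{-t}$.

Finally \eqref{mto} gives
\[
\Ex[Z_m;\mathcal G]\le\Ex\bigl[e^{-(\beta-1)Y_m};\ Y_j\ge h_j\text{ for }j\le m\bigr]\le C(1+t)m^{-\kappa}e^{(\beta-1)t}.
\]
The last step uses \eqref{ballot} if $\beta=1$. If $\beta>1$ it uses \eqref{bridge} and $h_m=\frac32\log m-t$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{measures} for Gaussian potentials]
(a) Suppose $\beta<1$. By \eqref{cov} the variance of $X_L(x)-X_L(y)$ is at most $2\log L+C$ on $\Omega\times\Omega$. Thus
\[
\Ex\bigl[\mu_L^+(\Omega)\mu_L^-(\Omega)\bigr]=L^{-4\beta^2}\iint_{\Omega\times\Omega}\Ex\,e^{2\beta(X_L(x)-X_L(y))}\,dx\,dy\le C.
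\]

Now suppose $\beta\ge1$, so $q<1$. By the Cauchy--Schwarz inequality, symmetry and translation invariance it is enough to bound $\Ex[\mu_L^+([0,1]^2)^q]$. For bounded $L$ the first moment suffices, so let $2^m\le L<2^{m+1}$ with $m\ge16$.

Put $V(x)=V_u$ for $x\in u$ and $|u|=m$. By \eqref{cov} the covariance of $V$ is at most that of $X_L$ plus a constant, and their variances differ by $O(1)$. Apply Theorem \ref{known}(iii) to $2\beta V$ and $2\beta(X_L+\xi)$, where $\xi$ is an independent Gaussian constant of fixed, sufficiently large, variance. This gives
\[
\Ex\bigl[\mu_L^+([0,1]^2)^q\bigr]\le C\,\Ex\Bigl(L\eps(L)\int_{[0,1]^2}e^{2\beta V}dx\Bigr)^q\le C\,\Ex(m^\kappa Z_m)^q,
\]
since the integral equals $2^{(4\beta-2)m}Z_m$. The right hand side is bounded by Lemma \ref{brw}, because $q\beta=3/4<1$.

\smallskip

(c) Apply Theorem \ref{known}(i) with $\gamma=2\beta$ to both $X$ and $-X$. Convergence in probability gives joint convergence. The law of each limit is locally translation invariant, and only countably many of a family of disjoint segments can carry mass. Hence $\partial\Omega$ is almost surely a null set, and the restrictions to $\Omega$ converge weakly.

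\smallskip

(b) We first claim that
\begin{equation}\label{tight}
\lim_{\delta\to0}\ \limsup_{L\to\infty}\ \Pb\bigl(\mu_L^+([0,1]^2)<\delta\bigr)=0.
\end{equation}
For $\beta\le1$ this follows from Theorem \ref{known}(i). For $\beta>1$ set $X_L'=\rho^L*X_L$, which again satisfies \eqref{cov}. If $x\in[1/4,3/4]^2$ and $L$ is large then Jensen's inequality gives
\[
e^{2\beta X_L'(x)}\le(\rho^L*e^{2\beta X_L})(x)\le CL^2\int_{[0,1]^2}e^{2\beta X_L}dy.
\]
Maximising over such $x$ we get
\[
\mu_L^+([0,1]^2)\ge C^{-1}\exp\Bigl(2\beta\bigl[\max X_L'-2\log L+\tfrac34\log\log L\bigr]\Bigr).
\]
Now \eqref{tight} follows from Theorem \ref{known}(ii).

Let $0<r<1$ and $rL\ge1$. On $[0,1]^2$ the covariance of $X_L(r\,\cdot)$ equals that of $X_{rL}$ plus $\log(1/r)$. For any square $S\subset\Omega$ of side $r$ the variable $r^{-z-2}\mu_L^\pm(S)$ therefore has the law of
\[
r^{-z-1}\,\frac{\eps(L)}{\eps(rL)}\,\exp\bigl(2\beta\xi\sqrt{\log(1/r)}\bigr)\,\mu_{rL}^+([0,1]^2),
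\]
where $\xi$ is now an independent standard Gaussian variable. The deterministic factor tends to $1/r$ as $L\to\infty$, and $r^{-1}\exp(2\beta\xi\sqrt{\log(1/r)})\to\infty$ as $r\to0$. Together with \eqref{tight} this proves (b).
\end{proof}

\section{The measures for alloy-type potentials}\label{alloy:sec}

We transfer the estimates of Section \ref{gauss:sec} by interpolation, as is done for spin glasses in \cite{CH}. Only a constant factor is lost, because the coefficients of $\phi$ have summable cubes.

Let $\mathcal X$ be a square or a product of two squares, and let $\lambda$ be a positive multiple of Lebesgue measure on $\mathcal X$. Let $F:\R\to(0,\infty)$ be smooth, with $|F^{(k)}|\le C_0F$ for $k=1,2,3$. For a real function $\psi$ on $\mathcal X$ set
\[
\Phi(\psi)=F\Bigl(\log\int_{\mathcal X}e^\psi\,d\lambda\Bigr).
\]

\begin{lem}\label{compare}
We have $\Ex\,\Phi(\psi)\le C\,\Ex\,\Phi(\psi')$ in each of the following cases, with $C$ depending only on $C_0$ and the law of the $\omega_{j,l}$.
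\begin{enumerate}
\item[(i)] $\psi$ and $\psi'$ are continuous centred Gaussian fields whose covariances differ by at most $C_0$.
\item[(ii)] $\psi=\sum_i\omega_ia_i$ and $\psi'=\sum_i\omega_i'a_i$. Here the $\omega_i$ are independent with the law of the $\omega_{j,l}$, the $\omega_i'$ are independent centred Gaussians of variance $g$, and the $a_i$ are continuous functions with $\sup_{\mathcal X}\sum_i|a_i|^3\le C_0$ and $\sup_{\mathcal X}\sum_ia_i^2<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\langle\cdot\rangle$ for the mean with respect to the probability measure proportional to $e^\psi d\lambda$. The second derivative of $\Phi$ in the directions $a,a'$ is
\[
(F''-F')\langle a\rangle\langle a'\rangle+F'\langle aa'\rangle.
\]
It is given by a measure on $\mathcal X^2$ of total variation at most $3C_0\Phi$. One more differentiation and H\"older's inequality give
\begin{equation}\label{third}
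|\partial_a^3\Phi|\le C\Phi\,\langle|a|^3\rangle.
\end{equation}
Take $\psi$ and $\psi'$ independent and put $\psi_t=\sqrt t\,\psi+\sqrt{1-t}\,\psi'$. It suffices to show
\begin{equation}\label{gronwall}
\Bigl|\frac d{dt}\Ex\,\Phi(\psi_t)\Bigr|\le C\,\Ex\,\Phi(\psi_t),\qquad0<t<1.
\end{equation}

In case (i) Gaussian integration by parts expresses the derivative as half the expected pairing of the above measure with the difference of the covariances. This gives \eqref{gronwall}.

In case (ii) suppose first that the sums are finite, and write $\partial_i=\partial_{a_i}$. The derivative is
\[
\frac12\sum_i\Ex\Bigl[\Bigl(\frac{\omega_i}{\sqrt t}-\frac{\omega_i'}{\sqrt{1-t}}\Bigr)\partial_i\Phi(\psi_t)\Bigr].
\]
Integration by parts gives $(1-t)^{-1/2}\Ex[\omega_i'\partial_i\Phi]=g\,\Ex\,\partial_i^2\Phi$. Taylor's theorem in the bounded variable $\omega_i$ gives
\[
\bigl|t^{-1/2}\Ex[\omega_i\partial_i\Phi]-g\,\Ex\,\partial_i^2\Phi\bigr|\le C\,\Ex\sup|\partial_i^3\Phi|,
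\]
where the supremum is over a fixed bounded interval of values of $\omega_i$. Since $|a_i|\le C_0^{1/3}$, varying $\omega_i$ in this interval changes $\Phi$ and $\langle|a_i|^3\rangle$ by bounded factors only. By \eqref{third} the derivative is therefore bounded in modulus by $C\,\Ex[\Phi\,\langle\sum_i|a_i|^3\rangle]$, and \eqref{gronwall} follows.

For infinite sums, the partial sums converge in mean square at each point and are uniformly sub-Gaussian. The corresponding integrals $\int e^\psi d\lambda$ thus converge in $L^1$. By Jensen's inequality they have bounded moments of every positive and negative order. Since $F(u)\le F(0)e^{C_0|u|}$ we can pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{measures} for alloy-type potentials]
Take $R_0$ as in Section \ref{gauss:sec}. Choose $\zeta$ so that $\phi-\zeta=\sum_{j,l}\omega_{j,l}a_{j,l}$, where
\[
a_{j,l}(x)=\begin{cases}f_l(x-j)&\text{if $|j|\le2R_0L$,}\\f_l(x-j)-f_l(-j)&\text{if $|j|>2R_0L$.}\end{cases}
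\]
Let $x,y\in L\Omega$ and put $d=1+|x-y|$. We claim that
\begin{equation}\label{alloycov}
\sum_{j,l}|a_{j,l}(x)|^3\le C,\qquad
g\sum_{j,l}a_{j,l}(x)a_{j,l}(y)=\beta^2\log\frac Ld+O(1).
\end{equation}

For $|j|>2R_0L$ we have $|a_{j,l}|\le CL|j|^{-2}$ on $L\Omega$, so these indices contribute $O(1)$ to both sums. For the other indices $|a_{j,l}(x)|\le C(1+|x-j|)^{-1}$. This proves the first estimate. It also shows that the indices with $|x-j|\le2d$ contribute $O(1)$ to the second sum. For each remaining index
\[
\sum_lf_l(x-j)f_l(y-j)=\frac1{4\pi^2|x-j|^2}+O\bigl(d\,|x-j|^{-3}\bigr).
\]
The disc $\{|j|\le2R_0L\}$ lies between the discs centred at $x$ with radii $R_0L$ and $3R_0L$. Summation therefore gives $\frac1{2\pi}\log(L/d)+O(1)$. As $g/2\pi=\beta^2$, this proves \eqref{alloycov}.

By \eqref{alloycov} and \eqref{cov} we may use Lemma \ref{compare}(ii) to replace the $\omega_{j,l}$ by Gaussian variables, and then Lemma \ref{compare}(i) to replace the resulting field by $\beta X_L$. For (a) we do this with
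\begin{gather*}
\mathcal X=\Omega\times\Omega,\qquad\psi(x,y)=2\phi(Lx)-2\phi(Ly),\\
d\lambda=(L\eps(L))^2\,dx\,dy,\qquad F(u)=e^{qu/2}.
\end{gather*}
For (b) we take
\begin{gather*}
\mathcal X=S,\qquad\psi(x)=\pm2[\phi(Lx)-\zeta],\\
d\lambda=r^{-z-2}L\eps(L)\,dx,\qquad F(u)=(1+e^u)^{-1}.
\end{gather*}
In each case the expectation in Proposition \ref{measures} is at most a constant times its counterpart for the Gaussian potential. The constant is independent of $L$, $r$ and $S$, so the result follows from Section \ref{gauss:sec}.
\end{proof}

\begin{thebibliography}{DRSV2}
\small

\bibitem[Ac]{Ac} J.~Acosta, \emph{Tightness of the recentered maximum of log-correlated Gaussian fields}, Electron.\ J.\ Probab.\ \textbf{19} (2014) no.~90.

\bibitem[AC]{AC} Y.~Aharonov and A.~Casher, \emph{Ground state of a spin-1/2 charged particle in a two-dimensional magnetic field}, Phys.\ Rev.\ A \textbf{19} (1979) 2461--2462.

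\bibitem[Ai]{Ai} E.~A\"{\i}d\'ekon, \emph{Convergence in law of the minimum of a branching random walk}, Ann.\ Probab.\ \textbf{41} (2013) 1362--1426.

\bibitem[B]{B} N.~Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron.\ Commun.\ Probab.\ \textbf{22} (2017) no.~27.

\bibitem[BS]{BS} M.~Sh.~Birman and M.~Z.~Solomyak, \emph{Estimates of singular numbers of integral operators}, Russian Math.\ Surveys \textbf{32} (1977) 15--89.

\bibitem[BDG]{BDG} M.~Biskup, J.~Ding and S.~Goswami, \emph{Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field}, Commun.\ Math.\ Phys.\ \textbf{373} (2020) 45--106.

\bibitem[CH]{CH} P.~Carmona and Y.~Hu, \emph{Universality in Sherrington--Kirkpatrick's spin glass model}, Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.\ \textbf{42} (2006) 215--222.

\bibitem[CL]{CL} D.~Carpentier and P.~Le~Doussal, \emph{Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models}, Phys.\ Rev.\ E \textbf{63} (2001) 026110.

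\bibitem[CMW]{CMW} C.~Chamon, C.~Mudry and X.-G.~Wen, \emph{Localization in two dimensions, Gaussian field theories, and multifractality}, Phys.\ Rev.\ Lett.\ \textbf{77} (1996) 4194--4197.

\bibitem[DRSV1]{DRSV1} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas, \emph{Critical Gaussian multiplicative chaos: convergence of the derivative martingale}, Ann.\ Probab.\ \textbf{42} (2014) 1769--1808.

\bibitem[DRSV2]{DRSV2} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas, \emph{Renormalization of critical Gaussian multiplicative chaos and KPZ relation}, Commun.\ Math.\ Phys.\ \textbf{330} (2014) 283--330.

\bibitem[E1]{E1} D.~M.~Elton, \emph{Approximate zero modes for the Pauli operator on a region}, J.\ Spectr.\ Theory \textbf{6} (2016); arXiv:1408.3678.

\bibitem[E2]{E2} D.~M.~Elton, \emph{Asymptotics for Erd\H{o}s--Solovej zero modes in strong fields}, Ann.\ Henri Poincar\'e \textbf{17} (2016); arXiv:1505.06019.

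\bibitem[EM]{EM} F.~Evers and A.~D.~Mirlin, \emph{Anderson transitions}, Rev.\ Mod.\ Phys.\ \textbf{80} (2008) 1355--1417.

\bibitem[F]{F} K.~Fan, \emph{Maximum properties and inequalities for the eigenvalues of completely continuous operators}, Proc.\ Nat.\ Acad.\ Sci.\ U.S.A.\ \textbf{37} (1951) 760--766.

\bibitem[HL]{HL} B.~Horovitz and P.~Le~Doussal, \emph{Freezing transitions and the density of states of two-dimensional random Dirac Hamiltonians}, Phys.\ Rev.\ B \textbf{65} (2002) 125323.

\bibitem[HS]{HS} Y.~Hu and Z.~Shi, \emph{Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees}, Ann.\ Probab.\ \textbf{37} (2009) 742--789.

\bibitem[JSW]{JSW} J.~Junnila, E.~Saksman and C.~Webb, \emph{Decompositions of log-correlated fields with applications}, Ann.\ Appl.\ Probab.\ \textbf{29} (2019) 3786--3820.

\bibitem[K]{K} J.-P.~Kahane, \emph{Sur le chaos multiplicatif}, Ann.\ Sci.\ Math.\ Qu\'ebec \textbf{9} (1985) 105--150.

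\bibitem[KV]{KV} M.~Kotowski and B.~Vir\'ag, \emph{Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups}, Commun.\ Math.\ Phys.\ \textbf{352} (2017) 905--933.

\bibitem[L]{L} H.~Lacoin, \emph{Critical Gaussian multiplicative chaos revisited}, Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.\ \textbf{60} (2024).

\bibitem[LFSG]{LFSG} A.~W.~W.~Ludwig, M.~P.~A.~Fisher, R.~Shankar and G.~Grinstein, \emph{Integer quantum Hall transition: an alternative approach and exact results}, Phys.\ Rev.\ B \textbf{50} (1994) 7526--7552.

\bibitem[M]{M} T.~Madaule, \emph{Convergence in law for the branching random walk seen from its tip}, J.\ Theoret.\ Probab.\ \textbf{30} (2017) 27--63.

\bibitem[MDH]{MDH} O.~Motrunich, K.~Damle and D.~A.~Huse, \emph{Particle-hole symmetric localization in two dimensions}, Phys.\ Rev.\ B \textbf{65} (2002) 064206.

\bibitem[MRF]{MRF} C.~Mudry, S.~Ryu and A.~Furusaki, \emph{Density of states for the $\pi$-flux state with bipartite real random hopping only: a weak disorder approach}, Phys.\ Rev.\ B \textbf{67} (2003) 064202.

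\bibitem[RV]{RV} R.~Robert and V.~Vargas, \emph{Gaussian multiplicative chaos revisited}, Ann.\ Probab.\ \textbf{38} (2010) 605--631.

\end{thebibliography}
\end{document}
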